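\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}^2}
\newcommand{\M}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\crr}{cr}
\DeclareMathOperator{\Var}{Var}

\title{Borel Anosov representations of surface groups into $\SL(4,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the only Borel Anosov representations of a closed surface group into $\SL(4,\R)$ are the Hitchin representations. Davalo had obtained this conclusion for representations that are symplectic and maximal; both assumptions are removed.
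\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $\Gamma$ be the fundamental group of a closed oriented surface of genus at least $2$. A representation $\Gamma\to\SL(d,\R)$ is \emph{Hitchin} if, up to conjugation in $\GL(d,\R)$, it can be deformed to a Fuchsian representation followed by the irreducible representation of $\SL(2,\R)$ of dimension $d$ \cite{Hit}. Labourie \cite{Lab} introduced Anosov representations in order to study them. He proved that they have the strongest of the Anosov properties, the one relative to the Borel subgroup: they are \emph{Borel Anosov}.

\medskip

The converse fails in odd dimension $d\geq 3$, as one sees by adding a trivial summand to the irreducible Fuchsian representation of dimension $d-1$. For $d=3$ these are the examples of Barbot \cite{Bar}. Yao and Zhang \cite{YZ} recently showed that it fails whenever $d$ is a multiple of $3$, which gave the first counterexamples in even dimension.

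For $d=4$ the question was raised by Canary and Tsouvalas \cite{CT}, who proved that Borel Anosov representations of $\Gamma$ are then irreducible; see also \cite[Questions 50.6 and 50.7]{Can}. The closest previous result is due to Davalo \cite{Dav}: a Borel Anosov representation is Hitchin if it takes values in $\Sp(4,\R)$ and has maximal Toledo invariant. We settle the question in dimension four.

\begin{thm}\label{thm:main}
Every Borel Anosov representation $\rho:\Gamma\to\SL(4,\R)$ is Hitchin.
\end{thm}

\begin{cor}
Every Borel Anosov representation $\rho:\Gamma\to\Sp(4,\R)$ is Hitchin, whatever its Toledo invariant is assumed to be.
\end{cor}

Thus, for $2\leq d\leq 7$, the converse of Labourie's theorem holds exactly when $d=2$ or $d=4$. Our method is specific to dimension four. It does not decide the case of even $d\geq 8$ prime to $3$, nor that of $\Sp(2n,\R)$ for $n\geq 3$.

\medskip

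Davalo's proof rests on the differentiability of the boundary map into the space of Lagrangians. No such regularity is available here, and we use the compactness of the surface instead.

In Section \ref{sec:charts} we attach to $\rho$ a winding number $\iota\in\{0,\pm1,\pm2\}$, its \emph{index}. To exclude the values $0$ and $\pm1$ we build an invariant geodesic lamination whose complementary regions are labelled by subspaces touching the limit curve. The Anosov flow gives a second family of subspaces, which moves along the leaves. Together they define finitely many cross ratios whose product is $1$ for formal reasons (Section \ref{sec:product}), although all of them lie on the same side of $1$.

When $\iota=\pm1$ the lamination comes from a convex hull in $\mathbb{RP}^3$ (Section \ref{sec:odd}). When $\iota=0$ it comes from an invariant surface in the space of planes, which we obtain as the boundary of a future set for a causal relation (Sections \ref{sec:touch} and \ref{sec:zero}). Finally, in Section \ref{sec:hyper}, we show that $\iota=\pm2$ implies hyperconvexity, and we conclude as in \cite{Dav} with theorems of Labourie and Guichard.

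\medskip

Several of the tools are classical. Bending laminations of convex hulls and their approximation by bands go back to Thurston \cite{Thu}; in $\mathbb{RP}^3$ such laminations were studied by Bobb and Farre \cite{BF}. The lamination of Section \ref{sec:zero} is modelled on the constructions of Mess \cite{Mess} and Kulkarni--Pinkall \cite{KP}. The averaging argument in Lemma \ref{lem:omega} is the usual proof of Kirszbraun's theorem.

\section{Anosov representations.}\label{sec:anosov}

We write $V=\R^4$ and $S=\Gamma\backslash\Hh$. We parametrize $\partial\Gamma=\partial\Hh$ counterclockwise by $\R/2\pi\Z$, and use the same letter for a real number and its class. A triple is \emph{positive} if it has representatives $x<y<z<x+2\pi$.

From now on $\rho:\Gamma\to\SL(V)$ is Borel Anosov. This means the following \cite{Lab,GW}. There is a continuous equivariant map $x\mapsto(x^1\subset x^2\subset x^3)$ from $\partial\Gamma$ to the space of full flags, such that $x^k\oplus y^{4-k}=V$ for $x\neq y$. For a unit vector $v\in T^1\Hh$ pointing from $y$ to $x$, put
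$$L_i(v)=x^i\cap y^{5-i},\qquad 1\leq i\leq 4,$$
where $x^4=V$. Choose a continuous equivariant family of norms on $V$ parametrized by $\Hh$. Then, for nonzero $u\in L_i(v)$ and $u'\in L_{i+1}(v)$, the ratio $\|u\|/\|u'\|$ decays exponentially along the geodesic directed by $v$, uniformly in $v$.

\begin{lem}\label{lem:norms}
The lines $L_i(v)$ carry continuous equivariant norms, which agree on $L_i(v)=L_{5-i}(-v)$, and for which the ratios above are strictly decreasing along the geodesic flow.
\end{lem}

\begin{proof}
Average the logarithm of the given norms along the flow over a time interval $[-T,T]$, with $T$ large.
\end{proof}

\begin{thm}[\cite{CT}]\label{thm:irr}
A Borel Anosov representation of a closed surface group into $\SL(4,\R)$ is irreducible.
\end{thm}

Restricting $\rho$ to a subgroup of finite index does not change the boundary map. In Sections \ref{sec:charts} to \ref{sec:zero} we do so whenever we need $\Gamma$ to preserve one of finitely many choices.

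\medskip

Triples have a convenient normal form. Fix vectors $u_1,u_2,u_3$ spanning $\R^2$ with $u_1+u_2+u_3=0$. If $x_1,x_2,x_3\in\partial\Gamma$ are distinct, the planes $x_i^2$ are pairwise transverse, so there is a decomposition $V=\R^2\otimes W$, depending continuously on the triple, such that
\begin{equation}\label{eq:triple}
x_i^2=u_i\otimes W,\qquad x_i^1=u_i\otimes \mathsf p_i,\qquad x_i^3=u_i\otimes W+\R^2\otimes \mathsf q_i
\end{equation}
for some lines $\mathsf p_i,\mathsf q_i\subset W$. For $i\neq j$ the projection $x_i^2\to V/x_j^2$ induces the identity of $\mathbb P(W)$.

\section{Charts of the space of planes and the index.}\label{sec:charts}

A volume form $\det$ on $V$ turns the wedge product into a symmetric form $\langle\cdot,\cdot\rangle$ of signature $(3,3)$ on $\bigwedge^2V$. Oriented planes are its isotropic rays, and two planes are transverse exactly when their product is nonzero.

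For $x\in\R$, let $\Lambda_x$ be $x^2$ with a continuously varying orientation. The sign of $\langle\Lambda_x,\Lambda_y\rangle$ is constant for $x<y<x+2\pi$, and we choose the volume form that makes it positive. Comparing the pairs $(x,y)$ and $(y,x+2\pi)$ gives $\Lambda_{x+2\pi}=\Lambda_x$. Let $\Omega$ be the set of oriented planes $P$ such that $\langle P,\Lambda_x\rangle>0$ for all $x$.

\medskip

Given $L\in\Omega$, take an isomorphism $V\simeq\C\oplus\C$ sending $L$ to $0\oplus\C$. The oriented planes $P$ with $\langle P,L\rangle>0$ are the graphs of the maps
$$A_P(\zeta)=s\zeta+\sigma\bar\zeta,\qquad (s,\sigma)\in\C^2.$$
We write $P=(s,\sigma)$, $\Lambda_x=(s_x,\sigma_x)$ and $A_x=A_{\Lambda_x}$. After conjugating the second factor if necessary, $\langle P,P'\rangle$ has the sign of
$$\det(A_P-A_{P'})=|s-s'|^2-|\sigma-\sigma'|^2 .$$
In particular
\begin{equation}\label{eq:contr}
|\sigma_x-\sigma_y|<|s_x-s_y|\qquad\text{for }x\neq y\text{ in }\partial\Gamma,
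\end{equation}
so $x\mapsto s_x$ is a Jordan curve $J$. After conjugating both factors if necessary, $J$ turns counterclockwise. We call such a chart \emph{admissible}. These two conditions single out one of the four components of the set of isomorphisms sending $L$ to $0\oplus \C$. Let $D$ be the bounded component of $\C\setminus J$, and put
$$K_s=\{\sigma\in\C:\ |\sigma-\sigma_x|\leq|s-s_x|\text{ for all }x\}.$$

\begin{lem}\label{lem:omega}
The set $\Omega$ has two connected components $\Omega^+$ and $\Omega^-$. In an admissible chart with $L\in\Omega^-$, the convex set $K_s$ has nonempty interior for $s\notin J$, and
$$\Omega^+=\{(s,\sigma):s\in D,\ \sigma\in\operatorname{int}K_s\}.$$
\end{lem}

\begin{proof}
Consider any admissible chart and $s\notin J$. Let $\sigma$ minimize the quantity $m=\max_x(|\sigma-\sigma_x|^2-|s-s_x|^2)$. Then $\sigma=\int\sigma_x\,d\mu$ for a probability measure $\mu$ carried by the points where the maximum is attained. By \eqref{eq:contr},
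$$m=\Var_\mu(\sigma_x)-\Var_\mu(s_x)-\Big|s-\int s_x\,d\mu\Big|^2<0 .$$
So $K_s$ has nonempty interior. Hence the part of $\Omega$ in the chart has two components: a bounded one over $D$, and an unbounded one.

Now write $\bigwedge^2V=\R^3\oplus\R^3$ with $\langle(a,b),(a',b')\rangle=b\cdot b'-a\cdot a'$. Oriented planes form $S^2\times S^2$, and $\Lambda_x=(a_x,b_x)$ satisfies $d(b_x,b_y)<d(a_x,a_y)$ for $x\ne y$. The Jordan curve $(a_x)$ cuts $S^2$ into two discs, and no point of $\Omega$ lies over the curve. Let $\Omega^\pm$ be the parts of $\Omega$ over the two discs.

They are nonempty. Indeed, for every probability measure $\mu$ we have $|\int b_x\,d\mu|\geq|\int a_x\,d\mu|$, with strict inequality unless $\mu$ is a Dirac mass. So if $a$ is off the curve, $|\int b_x\,d\mu|>a\cdot\int a_x\,d\mu$. By the minimax theorem some $b$ with $|b|\leq1$ satisfies $b\cdot b_x>a\cdot a_x$ for all $x$. Also $0$ is not in the convex hull of the $b_x$, so some $b_0$ satisfies $b_0\cdot b_x>0$ for all $x$. Adding a multiple of $b_0$ to $b$ gives $|b|=1$.

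Let $P=(a,b)\in\overline{\Omega^+}$ and $L=(a',b')\in\Omega^-$. A shortest arc from $a$ to $a'$ contains some $a_x$, so
$$d(b,b')\leq d(b,b_x)+d(b_x,b')<d(a,a_x)+d(a_x,a')=d(a,a').$$
Thus $\langle P,L\rangle>0$, and $\Omega^+$ is bounded in the chart of $L$. Being open and closed in $\Omega$, it is the component over $D$. By symmetry $\Omega^-$ is connected too.
\end{proof}

From now on we only use admissible charts with $L\in\Omega^-$. They form a connected set. We assume that $\Gamma$ preserves the family $(\Lambda_x)$ and each of $\Omega^\pm$, so that it acts on this set of charts.

\medskip

By the Schoenflies theorem, $(\overline D,J)$ is isotopic to the unit disc with $s_x=e^{ix}$. So there is a continuous determination $\theta(s,x)$ of $\arg(s-s_x)$, defined for $x\in\R$ and $s\in\overline D\setminus\{s_x\}$. It satisfies
\begin{equation}\label{eq:theta}
\theta(s,x+2\pi)=\theta(s,x)+2\pi,\qquad \theta(s_x,y)=\theta(s_y,x)+\pi\quad(x<y<x+2\pi),
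\end{equation}
because these identities hold for the round disc and persist along the isotopy.

Identify $x^2$ with $\C$ by the first projection, and $V/x^2$ with $\C$ by $(\zeta,\omega)\mapsto\omega-A_x\zeta$. Lines in these planes are then described by angles modulo $\pi$. The projections $x^2\to V/y^2$ and $y^2\to V/x^2$ are $\pm(A_y-A_x)$. For $x<y<x+2\pi$ we lift their action on angles as follows: $f_{xy}(g)$ is the argument of $(A_y-A_x)e^{ig}$ at distance less than $\pi/2$ from $g+\theta(s_y,x)$. This is an increasing diffeomorphism of $\R$ commuting with the translation by $\pi$, and \eqref{eq:theta} gives
\begin{equation}\label{eq:fshift}
f_{y,x+2\pi}=f_{xy}+\pi,\qquad f_{x+2\pi,y+2\pi}=f_{xy}+2\pi.
\end{equation}

Let $p_x,q_x\in\R$ be continuous determinations of the angles of $x^1\subset x^2$ and of $x^3/x^2\subset V/x^2$. Since $x^1\not\subset y^3$, we can shift $q$ by a multiple of $\pi$ so that
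\begin{equation}\label{eq:pq}
q_y<f_{xy}(p_x)<q_y+\pi\qquad(x<y<x+2\pi).
\end{equation}

\begin{defn}
The \emph{index} is the integer $\iota$ such that
$$p_{x+2\pi}=p_x+(\iota-1)\pi,\qquad q_{x+2\pi}=q_x+(\iota+1)\pi .$$
\end{defn}

The same integer appears in both formulas by \eqref{eq:fshift} and \eqref{eq:pq}. By connectedness it does not depend on the chart. Applying \eqref{eq:pq} to the pair $(y,x+2\pi)$ we get
\begin{equation}\label{eq:qp}
q_x+\iota\pi<f_{xy}(p_y)<q_x+(\iota+1)\pi\qquad(x<y<x+2\pi).
\end{equation}

\begin{lem}\label{lem:bound}
One has $|\iota|\leq2$.
\end{lem}

\begin{proof}
For $y$ close to $x$ we have $|p_x-p_y|<\pi$, hence $|f_{xy}(p_x)-f_{xy}(p_y)|<\pi$. Compare \eqref{eq:pq} with \eqref{eq:qp} and let $y$ tend to $x$.
\end{proof}

\section{A product of cross ratios.}\label{sec:product}

Let $E$ be a finite dimensional representation of $\Gamma$. For $P,Q\in\mathbb P(E^*)$ and $N,N'\in\mathbb P(E)$ put
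$$\crr(P,Q;N,N')=\frac{P(N)\,Q(N')}{P(N')\,Q(N)},$$
which we regard as defined only when the four factors are nonzero.

Let $\lambda\subset\Hh$ be a nonempty $\Gamma$-invariant geodesic lamination. The components of $\Hh\setminus\lambda$ are its \emph{plaques}. Suppose given an equivariant map $R\mapsto P_R$ from the set of plaques to $\mathbb P(E^*)$, and a continuous equivariant map $N:\lambda\to\mathbb P(E)$.

\begin{defn}
A \emph{narrowing band} is a sequence $(\ell_n^-,\ell_n^+,a_n,b_n)$ such that:
\begin{itemize}
\item $\ell_n^-$ and $\ell_n^+$ are oriented leaves converging to one oriented leaf $\ell$, and $\ell_n^+$ is equal to $\ell_n^-$ or lies on its right;
\item $\ell_n^-$ bounds a plaque $R_n^-$ on its left, and $\ell_n^+$ bounds a plaque $R_n^+$ on its right;
\item $a_n,b_n\in\lambda$ converge to distinct points $a,b\in\ell$, with $b$ after $a$.
\end{itemize}
We write $P_n=P_{R_n^-}$, $Q_n=P_{R_n^+}$ and $c_n=\crr(P_n,Q_n;N(a_n),N(b_n))$.
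\end{defn}

\begin{prop}\label{prop:product}
There is a narrowing band for which no $c_n$ lies in $(1,\infty)$, and one for which no $c_n$ lies in $(0,1)$.
\end{prop}

\begin{proof}
We prove the first statement; the proof of the second is identical. In $S$, choose finitely many disjoint geodesic arcs transverse to $\lambda$, with endpoints off $\lambda$, which meet every half-leaf. They cut the leaves into segments whose lengths lie in a compact subset of $(0,\infty)$. Let $\varepsilon>0$. Since $\lambda$ is nowhere dense in these arcs, we can shrink them to finitely many disjoint arcs of length less than $\varepsilon$, the \emph{ties}, which contain the same points of $\lambda$. We discard the ties that miss $\lambda$.

Nearby segments run parallel between the same two ties. So the segments fall into finitely many \emph{bands}, that is, maximal families of consecutive parallel segments. Each of the two extreme segments of a band borders a plaque on its outer side. Across the middle of each band draw a \emph{crossbar}: an arc with endpoints in these two plaques, which meets each segment of the band once and meets no other segment. The crossbars cut a thin neighbourhood of the union of the ties and the bands into discs, one around each tie. The rest of $S$ is disjoint from $\lambda$. Subdividing it, we get a cell decomposition of $S$ in which the crossbars are the only edges meeting $\lambda$. Lift it to $\Hh$.

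To each vertex $v$ assign a vector $P_v$ representing $P_R$, where $R$ is the plaque containing $v$. To each face $F$ containing a tie assign a vector $N_F$ representing $N(a)$, for some point $a\in\lambda$ of this tie. Any other face $F$ lies in a plaque $R$, and we choose any $N_F$ with $P_R(N_F)\neq0$. Since $\Gamma$ acts freely on the cells, these choices can be made equivariantly. For an edge $e$ from $v$ to $w$, with $F$ on its right and $F'$ on its left, put
$$c(e)=\crr(P_v,P_w;N_F,N_{F'}).$$
This does not depend on the orientation of $e$.

Suppose that $c(e)\in(1,\infty)$ for every crossbar. Each vertex of a face containing a tie lies in the same plaque as an endpoint of one of the crossbars of this face. Therefore $P_v(N_F)\neq0$ whenever $v$ is a vertex of $F$. For an edge that is not a crossbar, $P_v$ and $P_w$ are proportional, so $c(e)=1$. The product of the $c(e)$ over the edges of $S$ is therefore greater than $1$. But this product equals $1$: each corner $(v,F)$ contributes $P_v(N_F)$ once to the numerator and once to the denominator.

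Hence some crossbar has $c(e)\notin(1,\infty)$. Let $\varepsilon$ tend to $0$, move the corresponding bands into a fixed compact set by elements of $\Gamma$, and take a subsequence. Their extreme leaves, with the chosen points on their two ties, form the required narrowing band.
\end{proof}

\section{The case of odd index.}\label{sec:odd}

\begin{thm}\label{thm:odd}
The index is not $\pm1$.
\end{thm}

Assume that $\iota$ is odd. Then $p$ and $q$ change by multiples of $2\pi$ around the circle. So we can choose, continuously on $\partial\Gamma$, nonzero vectors $X_x\in x^1$, vectors $n_x\in x^2$ with $X_x\wedge n_x\in\Lambda_x$, and linear forms $Y_x$ with kernel $x^3$. By connectedness we may assume that $Y_y(X_x)>0$ for $x\neq y$, and that $\Gamma$ preserves the family of rays $\R_{>0}X_x$. Put $H_{xyz}=\det(X_x,X_y,X_z,\cdot)$.

\begin{lem}\label{lem:two}
There is a sign $\epsilon$ such that, for every positive triple $(x,y,z)$, the form $\epsilon H_{xyz}$ is positive on at least two of the vectors $n_x,n_y,n_z$.
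\end{lem}

\begin{proof}
Use \eqref{eq:triple} for $(x_1,x_2,x_3)=(x,y,z)$, with indices modulo $3$. As the three products $\langle\Lambda_{x_i},\Lambda_{x_j}\rangle$ are positive, the three orientations $\Lambda_{x_i}$ come from a single orientation of $W$. Write $X_{x_i}=u_i\otimes w_i$. If $w_{i+1}=cw_{i+2}$ with $c>0$, then $X_{x_{i+1}}+cX_{x_{i+2}}\in x_i^2$, although $Y_{x_i}$ is positive on this vector. So $w_1,w_2,w_3$ span three distinct rays. Their cyclic order is the same for all positive triples, by connectedness.

Now $H_{xyz}(n_{x_i})=\det(X_{x_i},n_{x_i},X_{x_{i+1}},X_{x_{i+2}})$ is a negative multiple of $\det_W(w_{i+1},w_{i+2})$, since $u_{i+2}\equiv-u_{i+1}$ modulo $u_i$. Three distinct rays cut $W$ into three sectors, at least two of which have angle less than $\pi$. The lemma follows.
\end{proof}

The sum $Y$ of two distinct forms $Y_y$ is positive on every $X_x$. Normalize $Y(X_x)=1$, and let $\mathcal C$ be the convex hull of the $X_x$ in the affine space $\{Y=1\}$. It is invariant under the projective action of $\Gamma$, and has an interior point $O$ by Theorem \ref{thm:irr}. The forms $Y_x$ show that its extreme points are exactly the $X_x$. They form a Jordan curve, which cuts the sphere $\partial\mathcal C$ into two discs.

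Let $\Delta$ be one of these discs, oriented by its boundary; we assume it is $\Gamma$-invariant. It is the disjoint union of open edges and open two-dimensional faces of $\mathcal C$. The edges are disjoint crosscuts of $\Delta$, and their union is closed in $\Delta$. As for Kleinian groups, the geodesics with the same endpoints form an invariant lamination $\lambda$, whose plaques correspond to the two-dimensional faces. It is nonempty, because the curve is not planar.

For a plaque $R$, let $P_R$ be the linear form vanishing on the corresponding face, with $P_R(O)=1$. If $(x,y,z)$ is a positive triple of vertices of the face, then $H_{xyz}=cP_R$. The sign of $c$ depends only on the orientation of $\Delta$ in $\partial\mathcal C$, and is reversed for the other disc. We choose $\Delta$ so that this sign is $\epsilon$.

\begin{lem}\label{lem:signodd}
If $y$ is a vertex of the face of $R$, then $P_R(n_y)\geq0$.
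\end{lem}

\begin{proof}
Suppose $P_R(n_y)<0$. By Lemma \ref{lem:two} no other vertex has this property, so $y$ is isolated among the vertices. Let $x<y<z$ be its two neighbours. For small $\eta>0$ put $H=P_R-\eta Y$. Fix a point in each of the intervals $(x,y)$ and $(y,z)$, and let $(x',t)$ and $(t',z')$ be the maximal intervals around these points on which $H(X_\bullet)>0$. As $\eta\to0$ we have $x'\to x$, $z'\to z$ and $t,t'\to y$.

The points $X_{x'},X_t,X_{t'},X_{z'}$ are the vertices of a convex quadrilateral in the plane $H=0$. For small $\eta$, the points $X_t$ and $X_{t'}$ lie on the same side of the line $X_{x'}X_{z'}$. Moreover the curve contains disjoint arcs from $X_{x'}$ to $X_t$ and from $X_{t'}$ to $X_{z'}$ in the closed disc $\partial\mathcal C\cap\{H\geq0\}$, so these two pairs are not linked. The cyclic order of the quadrilateral is therefore $x',t,t',z'$.

Hence $H_{x'tt'}$ is a positive multiple of $H_{x'tz'}$, which tends to $H_{xyz}$. For small $\eta$, the form $\epsilon H_{x'tt'}$ is then negative on both $n_t$ and $n_{t'}$. This contradicts Lemma \ref{lem:two}.
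\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
For $v\in T^1\Hh$ pointing to $x$, let $m(v)$ be the unit vector of $L_2(v)$, for the norm of Lemma \ref{lem:norms}, which is a positive multiple of $n_x$ modulo $X_x$. If $a\in\lambda$ and $\pm v$ are the unit vectors tangent to the leaf at $a$, put $N(a)=m(v)+m(-v)$. Along a leaf from $x$ to $y$ we have
\begin{equation}\label{eq:Nodd}
N(a)\equiv\alpha(a)n_x+\beta(a)n_y\pmod{X_x,X_y},
\end{equation}
with $\alpha,\beta>0$ and $\beta/\alpha$ strictly increasing.

Take $E=V$, and consider a narrowing band whose limit leaf goes from $x$ to $y$. Pass to a subsequence such that $P_n\to P$, $Q_n\to Q$ and $(Q_n-P_n)/|Q_n-P_n|\to Z$. The forms $P$ and $Q$ vanish on $X_x$ and $X_y$. By Lemma \ref{lem:signodd} they are nonnegative on $n_x$ and $n_y$. Neither vanishes on both, since $x^2\oplus y^2=V$. So they are positive on $N(a)$ and $N(b)$.

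The form $Q_n-P_n$ vanishes at $O$. It is nonnegative on the face of $R_n^-$ and nonpositive on the face of $R_n^+$, with strict signs in their interiors. Both faces have vertices tending to $X_x$ and to $X_y$. Hence $Z$ vanishes on $X_x$, $X_y$ and $O$, that is,
$$Z=\kappa\det(X_x,X_y,O,\cdot),\qquad\kappa\neq0.$$

Project $\partial\mathcal C$ radially from $O$ to a round sphere, and take a short great arc crossing the edge $X_xX_y$ from left to right. For large $n$, this arc passes through the interior of the face of $R_n^-$ and later through that of $R_n^+$. A linear form changes sign at most once along the arc, so $Q_n-P_n$ is positive at its left endpoint. Thus $Z$ is positive there. The sign of $\kappa$ therefore depends only on the orientation of $\Delta$.

The $2$-form $P\wedge Z$ has $X_x$ and $X_y$ in its kernel, and $(P\wedge Z)(O,\cdot)=Z$. So $P\wedge Z=\kappa\det(X_x,X_y,\cdot,\cdot)$. Since
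$$c_n-1=\frac{\big(P_n\wedge(Q_n-P_n)\big)(N(a_n),N(b_n))}{P_n(N(b_n))\,Q_n(N(a_n))},$$
for large $n$ the number $c_n$ is positive and $c_n-1$ has the sign of $\kappa\det(X_x,X_y,N(a),N(b))$. By \eqref{eq:Nodd} and the positivity of $\langle\Lambda_x,\Lambda_y\rangle$, this sign is nonzero and is the same for all narrowing bands. This contradicts Proposition \ref{prop:product}.
\end{proof}

\section{Planes touching the limit curve.}\label{sec:touch}

In this section and the next one we assume that $\iota=0$. For $P=(s,\sigma)$ put
$$\delta_x(P)=\det(A_P-A_x)=|s-s_x|^2-|\sigma-\sigma_x|^2 .$$
Let $\M$ be the boundary of $\Omega^+$ with the planes $\Lambda_x$ removed, so that
$$\M=\{(s,\sigma):s\in D,\ \sigma\in\partial K_s\}.$$
A \emph{contact point} of $P\in\M$ is a point $x$ with $\delta_x(P)=0$. Each $P\in\M$ has at least one. The segment from $P$ to $\Lambda_x$ is then called a \emph{generator}. Along it each $\delta_y$ is affine, and it is positive at $\Lambda_x$ for $y\neq x$. Consequently the interior points of a generator lie in $\M$ and have $x$ as their only contact point.

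\medskip

Choose $o(s)\in\operatorname{int}K_s$ continuously in $s\in D$. The universal cover $\wt\M$ is identified with $D\times\R$, where $(s,t)$ lies over the point of $\partial K_s$ with $\arg(\sigma-o(s))=t$. Let $x\in\R$ be a contact point of a point $(s,t)$. Write
$$s-s_x=re^{i\theta_x},\qquad\sigma-\sigma_x=re^{i\varphi_x},$$
with $\theta_x=\theta(s,x)$ and $|\varphi_x-t|<\pi/2$, which is possible because $o(s)$ is interior to $K_s$. Put
$$g_x=\tfrac12(\varphi_x-\theta_x+\pi),\qquad h_x=\tfrac12(\varphi_x+\theta_x).$$
The map $A_P-A_x$ has kernel $\R e^{ig_x}$ and image $\R e^{ih_x}$. Thus $g_x$ and $h_x$ are the angles of the lines $P\cap x^2$ and $(P+x^2)/x^2$. They are constant along the lifted generator. Because $\iota=0$, the numbers $g_x-p_x$ and $h_x-q_x$ do not change when $x$ is replaced by $x+2\pi$.

If $\delta_x(P)=\delta_x(P')=0$, the law of cosines gives
\begin{equation}\label{eq:cone}
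\det(A_P-A_{P'})=-4rr'\sin(g_x'-g_x)\sin(h_x'-h_x).
\end{equation}

\begin{lem}\label{lem:contact}
Let $x$ be a contact point of $(s,t)\in\wt\M$, and let $x<y<x+2\pi$.
\begin{itemize}
\item[(i)] $\big|f_{xy}(g_x)-\big(g_x+\theta(s,y)-\pi\big)\big|<\pi/2$.
\item[(ii)] If $y$ is also a contact point, then $0<\theta_y-\theta_x<2\pi$ and
$$h_y=f_{xy}(g_x),\qquad h_x=f_{xy}(g_y).$$
\item[(iii)] If $g_x\geq p_x$, then $h_x\geq q_x$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $P'=(s',\sigma')$ move along the generator. The nonzero vector $(A_y-A_{P'})e^{ig_x}$ is constant. It equals $(s_y-s')e^{ig_x}(1+\zeta)$ with $|\zeta|\leq1$, and $1+\zeta\neq0$ has positive real part. So the inequality, with $s'$ in place of $s$, persists along the generator. It holds at $s'=s_x$ by \eqref{eq:theta} and the definition of $f_{xy}$.

(ii) Follow $\theta(\cdot,x)$ along the segment from $s_y$ to $s$, and $\theta(\cdot,y)$ along the segment from $s_x$ to $s$. With \eqref{eq:theta} this gives $\theta_y-\theta_x=\pi-\alpha-\beta$, where $\alpha$ and $\beta$ are the signed angles at $s_x$ and $s_y$ of the triangle $s_xs_ys$. As $|\alpha+\beta|<\pi$, the first claim follows.

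By \eqref{eq:contr}, $\cos(\varphi_y-\varphi_x)>\cos(\theta_y-\theta_x)$. Since $|\varphi_y-\varphi_x|<\pi$, we get
$$0<(\theta_y-\theta_x)-(\varphi_y-\varphi_x)<2\pi,$$
which says that $|h_y-(g_x+\theta_y-\pi)|<\pi/2$. On the other hand $h_y\equiv f_{xy}(g_x)$ modulo $\pi$, because $(A_y-A_x)e^{ig_x}=(A_y-A_P)e^{ig_x}$. So $h_y=f_{xy}(g_x)$ by (i). The last formula is the same statement for the pair $(y,x+2\pi)$.

(iii) By \eqref{eq:pq} and (i), $q_y<f_{xy}(g_x)<g_x+\theta(s,y)-\pi/2$. As $y$ decreases to $x$, the right-hand side tends to $h_x$.
\end{proof}

Next we define a causal relation on $\wt\M$. A real affine plane $\Pi\subset\C^2$ is \emph{negative} if $\det$ is negative definite on its direction. We orient it by its projection to the $\sigma$ coordinate. Suppose that $\Pi$ meets $\Omega^+$. Each set $\Pi\cap\{\delta_x\geq0\}$ is then a round disc for the Euclidean metric $-\det$, and $\Pi\cap\overline{\Omega^+}$ is the intersection of these discs. Its boundary is a convex closed curve in $\M$, which we call a \emph{timelike circle}.

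The curves $\{s\}\times\partial K_s$ are examples. The negative planes through a given point of $\Omega^+$ form a connected set, so every timelike circle generates $\pi_1(\M)$. By \eqref{eq:cone} and the same deformation, $g_x$ and $h_x$ both increase along the positively oriented boundary of the disc $\Pi\cap\{\delta_x\geq0\}$.

Two points $P,Q\in\M$ are \emph{timelike related} if $\langle P,Q\rangle<0$. The open segment between them then lies in $\Omega^+$, since each $\delta_x$ is strictly concave on it. So they lie on a timelike circle. Given lifts $\wt P$ and $\wt Q$, we write $\wt P\prec\wt Q$ if $\wt Q$ comes after $\wt P$ on the lift of this circle. This does not depend on the circle, because the negative planes containing $P$ and $Q$ form a connected set. The relation $\prec$ is open, and for timelike related $P,Q$ exactly one of $\wt P\prec\wt Q$ and $\wt Q\prec\wt P$ holds.

\begin{prop}\label{prop:chain}
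Let $\wt P_0\prec\wt P_1\prec\dots\prec\wt P_k$. If $g_x\geq p_x$ for some contact point $x$ of $\wt P_0$, then $h_y\geq q_y$ for every contact point $y$ of $\wt P_k$.
\end{prop}

\begin{proof}
Fix $x<y<x+2\pi$ and a finite set $F\subset\partial\Gamma$ containing $x$ and $y$. We construct a function that does not decrease along the chain.

\medskip

\emph{Step 1: removing constraints.} Let $\M_F$ be the set of oriented planes $P$, other than the $\Lambda_z$ with $z\in F$, such that $\langle P,\Lambda_z\rangle\geq0$ for all $z\in F$, with equality for at least one $z$. These $z$ are the contact points of $P$. For each of them the angles $g_z,h_z\in\R/\pi\Z$ are defined, even if $P$ is outside the chart.

Call a semialgebraic path in $\M_F$ \emph{causal} if it can be cut into finitely many pieces, each with a fixed contact point $z$ for which $g_z$ and $h_z$ are nondecreasing. If such a piece has a second contact point $z'$, then $g_{z'}$ and $h_{z'}$ are nondecreasing too, because they correspond to $h_z$ and $g_z$ under the orientation preserving maps $f$.

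For $z\in F\setminus\{x,y\}$ define a continuous map $r_z:\M_F\to\M_{F\setminus\{z\}}$ by
$$r_z(P)=P-c\Lambda_z,\qquad c=\min_{z'\in F\setminus\{z\}}\frac{\langle P,\Lambda_{z'}\rangle}{\langle\Lambda_z,\Lambda_{z'}\rangle}.$$
It fixes every plane having a contact point other than $z$. If $z$ is a contact point of $P$, then $r_z(P)$ lies in the pencil spanned by $P$ and $z^2$. So it meets $z^2$, with the same angles $g_z$ and $h_z$, and it has a contact point in $F\setminus\{z\}$. By semialgebraicity and the previous paragraph, $r_z$ sends causal paths to causal paths.

Compose these maps, in a fixed order, until only $x$ and $y$ remain. On $\M_{\{x,y\}}$, the formulas $G=g_x$ when $x$ is a contact point, and $G=f_{xy}^{-1}(h_y)$ when $y$ is a contact point, agree where both apply. We obtain a continuous map $G:\M_F\to\R/\pi\Z$, nondecreasing along causal paths, and given by these two formulas on the planes in contact with $x$ or $y$.

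\medskip

\emph{Step 2: lifting.} For $(s,t)\in D\times\R$, let $P_F(s,t)\in\M_F$ be the plane $(s,\sigma)$ with $\arg(\sigma-o(s))=t$. Let $\wt G:D\times\R\to\R$ be a lift of $G\circ P_F$. For $s$ near $s_x$ the only contact point of $P_F(s,t)$ is $x$, and real numbers $g_x,h_x$ are defined as before. The same holds near $s_y$. Normalize $\wt G=g_x$ near $s_x$. Then $f_{xy}(\wt G)=h_y+n\pi$ near $s_y$, for some integer $n$.

We claim that $n=0$. The definition of $n$ involves only the curve $(s_z,\sigma_z)$, subject to \eqref{eq:contr}, and the map $o$. It is invariant under continuous deformations of these data. First multiply $\sigma_z$ and $o$ by a factor decreasing from $1$ to $0$, and then isotope $\overline D$ to the unit disc with $s_z=e^{iz}$. Now the point $(0,t)$ is in contact with both $x$ and $y$. Following its two generators, we find $\wt G=g_x$ and $f_{xy}(\wt G)=h_y+n\pi$ at this point. So $n=0$ by Lemma \ref{lem:contact}(ii), whose proof did not use the flags.

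Return to the original curve. Sliding along generators, we conclude that
\begin{equation}\label{eq:G}
\wt G=g_x\ \text{ where $x$ is a contact point},\qquad f_{xy}(\wt G)=h_y\ \text{ where $y$ is one},
\end{equation}
at all points of $\wt\M$.

\medskip

\emph{Step 3: the chain.} Join $\wt P_i$ to $\wt P_{i+1}$ along the lift of a timelike circle, contained in a negative plane $\Pi_i$. Let $F$ contain a contact point of each $P_i$. Replace each arc by the corresponding arc of the boundary of $\bigcap_{z\in F}(\Pi_i\cap\{\delta_z\geq0\})$. This gives a causal path in $\M_F$ through the $P_i$. If $F$ is dense enough, it is uniformly close to the original path. It then stays over $D$, and is the image under $P_F$ of a path from $\wt P_0$ to $\wt P_k$ in $D\times\R$. Hence $\wt G(\wt P_k)\geq\wt G(\wt P_0)$.

Let now $x$ be the contact point of the statement. If $y\neq x$ is a contact point of $\wt P_k$, then \eqref{eq:G} and \eqref{eq:pq} give
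$$h_y(\wt P_k)\geq f_{xy}\big(g_x(\wt P_0)\big)\geq f_{xy}(p_x)>q_y .$$
If $x$ itself is a contact point of $\wt P_k$, use any auxiliary point $y$. We get $g_x(\wt P_k)\geq g_x(\wt P_0)\geq p_x$, and Lemma \ref{lem:contact}(iii) gives $h_x(\wt P_k)\geq q_x$.
\end{proof}

\begin{prop}\label{prop:horizon}
There is a $1$-Lipschitz map $D\to\C$ whose graph $\mathcal H$ lies in $\M$ and is $\Gamma$-invariant. It contains the generators of its points, apart from their endpoints $\Lambda_x$. It has a continuous lift to $\wt\M$ on which
\begin{equation}\label{eq:zone}
g_x\leq p_x\quad\text{and}\quad h_x\geq q_x\qquad\text{for every contact point }x .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal A\subset\wt\M$ be the set of points having a contact point with $g_x>p_x$. Let $U$ be the set of endpoints of chains $\wt P_0\prec\dots\prec\wt P_k$ with $k\geq1$ and $\wt P_0\in\mathcal A$. This set is open. If $\wt P\in\overline U$ and $\wt P\prec\wt Q$, then $\wt Q\in U$. Therefore no two points of $\partial U$ are timelike related.

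We have $(s,t)\prec(s,t')$ for $0<t'-t<2\pi$. For large $t$ the point $(s,t)$ is in $\mathcal A$, and so it is in $U$ for slightly larger $t$. For very negative $t$ its contact points satisfy $h_y<q_y$, so it is not in $U$ by Proposition \ref{prop:chain}. These bounds are locally uniform in $s$. It follows that $\partial U$ is the graph of a continuous function $t(s)$. Its image $\mathcal H\subset\M$ has no timelike related points, so it is the graph of a $1$-Lipschitz map $\sigma(s)$.

This map extends continuously by $\sigma(s_x)=\sigma_x$. If $x$ is a contact point of $(s,\sigma(s))$, then $|\sigma(s)-\sigma_x|=|s-s_x|$, which forces the map to be affine on the segment from $s$ to $s_x$. So $\mathcal H$ contains the generators.

Suppose that \eqref{eq:zone} fails at some point of $\partial U$ with contact point $x$. Sliding along the generator, we may assume that $x$ is its only contact point. The contact points of nearby points are then close to $x$, so they all satisfy the same strict inequality. If it is $g>p$, a slightly lower point on the same vertical line is in $\mathcal A$, so our point is in the open set $U$, which is absurd. If it is $h<q$, then it holds at some point of $U$, contrary to Proposition \ref{prop:chain}.

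It remains to see that $\mathcal H$ is invariant, and for this it suffices to see that it does not depend on the chart. The manifold $\M$ does not, and we fix a universal cover. Changing the determinations of the angles adds a constant multiple of $\pi$ to $g_x-p_x$, which amounts to moving $\mathcal A$ by a deck transformation. Now move the chart continuously. The timelike circles through two given points can be chosen to move continuously, so $\prec$ does not change. The number $g_x-p_x$ varies continuously, and lies in $\pi\Z$ exactly when $x^1\subset P$; hence its sign does not change. So $\mathcal A$, $U$ and $\mathcal H$ are unchanged. As the set of charts is connected, this concludes the proof.
\end{proof}

\section{The case of index zero.}\label{sec:zero}

\begin{thm}\label{thm:zero}
The index is not $0$.
\end{thm}

We keep the assumption $\iota=0$ and the surface $\mathcal H$ of Proposition \ref{prop:horizon}, which we identify with $D$ and with its lift. For $P\in\mathcal H$, let $C(P)$ be the convex hull of its contact points in the closed Klein disc $\overline{\Hh}$.

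\begin{lem}
The interiors of the sets $C(P)$ that have nonempty interior are the plaques of a nonempty $\Gamma$-invariant geodesic lamination $\lambda$.
\end{lem}

\begin{proof}
Interior points of generators have a single contact point. So two generators issued from distinct points of $\mathcal H$, and ending at distinct points of $J$, are disjoint. Hence the contact sets of distinct points of $\mathcal H$ are not linked in $\partial\Gamma$.

Extend $C$ to $\overline D$ by $C(s_x)=\{x\}$. By \eqref{eq:contr} this map is upper semicontinuous. Identify $\overline D$ with the Klein disc by a homeomorphism extending $s_x\mapsto x$, and extend $C$ by the identity to the rest of the plane. For $a\in\Hh$, Kakutani's fixed point theorem applied to $s\mapsto s+a-C(s)$ on a large disc gives $s\in D$ with $a\in C(s)$. So the hulls cover $\Hh$.

Let $\lambda$ be the complement in $\Hh$ of the interiors of the hulls. It is closed, and it is the union of the boundary geodesics of the hulls, which are pairwise disjoint. If it were empty, a single plane $P$ would be in contact with all points. This plane would be $\Gamma$-invariant, contrary to Theorem \ref{thm:irr}.
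\end{proof}

For a plaque $R$, let $P_R\in\mathcal H$ be the plane such that $R$ is the interior of $C(P_R)$. We take $E=\bigwedge^2V$, identified with its dual.

For $v\in T^1\Hh$ pointing to $x$, choose unit vectors $e_1\in L_1(v)$ and $e_2\in L_2(v)$ forming a basis of $x^2$ oriented in the direction of increasing angles. Let $\nu(v)=\R(e_1+e_2)$. This line depends continuously and equivariantly on $v$. By Lemma \ref{lem:norms}, its angle strictly decreases along the geodesic flow. If $a\in\lambda$ and $\pm v$ are tangent to the leaf at $a$, put
$$N(a)=\nu(v)\oplus\nu(-v).$$

Consider a leaf from $x$ to $y$, with $x<y<x+2\pi$, and write $f=f_{xy}$. The lines $x^2\cap y^3$ and $y^2\cap x^3$ have angles $f^{-1}(q_y)$ and $f^{-1}(q_x)$. By \eqref{eq:pq} and \eqref{eq:qp}, the lines $N(a)\cap x^2$ and $N(a)\cap y^2$ have angles
$$\nu_x(a)\in\big(p_x,\,f^{-1}(q_y)+\pi\big),\qquad\nu_y(a)\in\big(p_y,\,f^{-1}(q_x)+\pi\big).$$
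As $a$ moves towards $y$, the angle $\nu_x$ strictly increases and $\nu_y$ strictly decreases. If $P\in\mathcal H$ is in contact with $x$ and $y$, then \eqref{eq:zone} and Lemma \ref{lem:contact}(ii) give
\begin{equation}\label{eq:intervals}
g_x\in[f^{-1}(q_y),p_x],\qquad g_y\in[f^{-1}(q_x),p_y].
\end{equation}
These intervals have length less than $\pi$, and $\nu_x-g_x$ and $\nu_y-g_y$ lie in $(0,\pi)$.

Up to scaling of $P$ and $N(a)$, their product is $\sin(\nu_x-g_x)\sin(\nu_y-g_y)\neq 0$. So if $Q$ is another plane meeting $x^2$ and $y^2$, with angles $g_x',g_y'$, we find
\begin{equation}\label{eq:cr}
\crr(P,Q;N(a),N(b))=\prod_{z\in\{x,y\}}\left(1+\frac{\sin(g_z'-g_z)\,\sin(\nu_z(b)-\nu_z(a))}{\sin(\nu_z(b)-g_z)\,\sin(\nu_z(a)-g_z')}\right).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Consider a narrowing band whose limit leaf goes from $x$ to $y$. Let $x_n\to x$ and $y_n\to y$ be the endpoints of $\ell_n^-$. After passing to a subsequence, $P_n\to P$ and $Q_n\to Q$, where $P,Q\in\mathcal H$ are in contact with $x$ and $y$. We show that $c_n>1$ for large $n$, along a further subsequence. This will contradict Proposition \ref{prop:product}.

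The generators from $P_n$ to $x_n$ and $y_n$ form a crosscut of $D$. The plane $Q_n$ has a contact point in the open arc $(x_n,y_n)$, and the corresponding generator misses the crosscut. So $Q_n$ lies on the right of the crosscut, that is, in the component adjacent to this arc. Near $P_n$, this component is the sector swept counterclockwise from the direction of $s_{x_n}$ to the direction of $s_{y_n}$.

\medskip

\emph{First case: $P\neq Q$.} We use primes for the angles of $Q$. The crosscuts from $s_x$ to $s_y$ through $P$ and through $Q$ meet only at their endpoints. They bound a quadrilateral in $D$ lying on the right of the first one. Looking at its angle at $s_x$ we get $\theta_x'<\theta_x$, that is,
$$h_x'-h_x<g_x'-g_x .$$
Both differences have absolute value less than $\pi$, by \eqref{eq:intervals} and the relation $h_x=f(g_y)$. Their product is nonpositive by \eqref{eq:cone}, since $P$ and $Q$ are not timelike related. Hence
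$$g_x'\geq g_x,\qquad g_y'\leq g_y,$$
and one of these inequalities is strict. Both factors of \eqref{eq:cr} are at least $1$, and one is larger. So $c_n>1$ for large $n$.

\medskip

\emph{Second case: $P=Q$.} In the chart, pass to a subsequence such that
$$\frac{Q_n-P_n}{|Q_n-P_n|}\longrightarrow Z=(\dot s,\dot\sigma).$$
Then $|\dot\sigma|\leq|\dot s|$, and in particular $\dot s\neq0$. We have $\delta_{x_n}(Q_n)\geq0=\delta_{x_n}(P_n)$, and the opposite inequality holds for the initial point of $\ell_n^+$, which also tends to $x$. Therefore $d\delta_x(Z)=0$, and likewise $d\delta_y(Z)=0$. So $Z$ is tangent to the surface of planes meeting $x^2$ and $y^2$, on which $(g_x,g_y)$ are coordinates. We use dots for derivatives in the direction $Z$.

By \eqref{eq:cone}, $\dot g_x\dot h_x\leq0$. Moreover $\dot h_x$ has the sign of $\dot g_y$, and $\dot h_y$ has the sign of $\dot g_x$. It follows that $\dot\theta_x=\dot h_x-\dot g_x$ and $\dot\theta_y=\dot h_y-\dot g_y$ are nonzero and have opposite signs.

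The vector $\dot s$ lies in the limit of the sectors described above. Let $\alpha,\beta\geq0$ be the angles it makes with the two sides, so that $\alpha+\beta=\theta_y-\theta_x<2\pi$. Then
$$\dot\theta_x=-\frac{|\dot s|\sin\alpha}{|s-s_x|},\qquad\dot\theta_y=\frac{|\dot s|\sin\beta}{|s-s_y|}.$$
So $\sin\alpha$ and $\sin\beta$ are nonzero and have the same sign. As $\alpha+\beta<2\pi$, both are positive. Thus $\dot\theta_x<0$, which gives $\dot g_x\geq0\geq\dot g_y$, with at least one strict inequality.

By \eqref{eq:cr}, the derivative of $\crr(P,\cdot\,;N(a),N(b))$ at $P$ in the direction $Z$ is positive. The cross ratio is a smooth function of its four arguments near $(P,P,N(a),N(b))$, and equals $1$ when the first two coincide. Hence $(c_n-1)/|Q_n-P_n|$ tends to this positive derivative, and $c_n>1$ for large $n$.
\end{proof}

\section{Hyperconvex representations.}\label{sec:hyper}

We use the following criterion, in the form in which it is applied in \cite[Section 7]{Dav}. The hypothesis is Labourie's property $H$; its case $k=1$ also gives $3$-hyperconvexity in dimension four. By \cite[Lemma 7.1]{Lab} these two properties imply hyperconvexity, and by \cite[Theorem 1]{Gui} hyperconvex representations are Hitchin.

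\begin{thm}[Labourie, Guichard]\label{thm:LG}
Let $\rho:\Gamma\to\SL(4,\R)$ be Borel Anosov. Suppose that for $k=1,2,3$ and all distinct $x,y,z\in\partial\Gamma$ the sum
\begin{equation}\label{eq:H}
(x^k\cap z^{5-k})+(y^k\cap z^{5-k})+z^{3-k}
\end{equation}
is direct, where $z^0=\{0\}$. Then $\rho$ is Hitchin.
\end{thm}

\begin{prop}\label{prop:two}
If $\iota=\pm2$, all the sums \eqref{eq:H} are direct.
\end{prop}

\begin{proof}
In the normal form \eqref{eq:triple} with $(x_1,x_2,x_3)=(x,y,z)$, the sum \eqref{eq:H} is direct if and only if $\mathsf p_1\neq\mathsf p_2$ for $k=1$, $\mathsf p_3\neq\mathsf q_3$ for $k=2$, and $\mathsf q_1\neq\mathsf q_2$ for $k=3$. So it suffices to show that the six lines $\mathsf p_i,\mathsf q_i$ are distinct, and we may assume $x<y<z<x+2\pi$.

The projections between the six planes $x^2$, $V/y^2$, $z^2$, $V/x^2$, $y^2$, $V/z^2$ form a hexagon, and their composition is projectively the identity. Hence
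$$f_{xz}^{-1}\circ f_{yz}\circ f_{xy}^{-1}\circ f_{xz}\circ f_{yz}^{-1}\circ f_{xy}$$
is a translation by a multiple of $\pi$. This multiple does not change when $\sigma_x,\sigma_y,\sigma_z$ are scaled down to $0$. The maps $f$ then become translations, so the multiple is zero.

The maps $f$ therefore identify the six angle coordinates with one copy of $\R$, the universal cover of $\mathbb P(W)$. There, \eqref{eq:pq} and \eqref{eq:qp} read
$$0<p_i-q_j<\pi,\qquad\iota\pi<p_j-q_i<(\iota+1)\pi$$
for $(i,j)=(x,y),(y,z),(x,z)$. For $\iota=2$ this gives
$$p_x<q_y+\pi<p_z-\pi<q_x+2\pi<p_y<q_z+\pi<p_x+\pi,$$
and for $\iota=-2$ it gives
$$p_x>q_y>p_z+\pi>q_x-\pi>p_y>q_z>p_x-\pi .$$
In both cases the six angles are distinct modulo $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The index depends only on the boundary map. By Lemma \ref{lem:bound} and Theorems \ref{thm:odd} and \ref{thm:zero}, it equals $\pm2$. Proposition \ref{prop:two} and Theorem \ref{thm:LG}, applied to the original group $\Gamma$, show that $\rho$ is Hitchin.
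\end{proof}

\end{document}
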